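\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\1}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Monotonicity of the Expected Number of Vertices\\ of Random Polytopes in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

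\begin{document}
\maketitle

\begin{abstract}\footnotesize
Let $P_N$ be the convex hull of $N$ independent uniform points in a convex
body $K\subset\R^n$, $n\geq2$. We prove that the expected number of vertices
of $P_N$ is a strictly increasing and concave function of $N$. This answers
Vu's monotonicity question for vertices in every dimension, with no
assumption on $K$ or $N$. The main step is a convexity theorem for the volume
of the Ulam floating bodies of $K$.

The same theorem shows that the expected number of facets increases with $N$
up to a factor $e^{Cn}$, and that
\[
 n^{n/2}e^{-Cn}\leq\frac{\E f_{n-1}(P_N)}{\E f_0(P_N)}\leq n^{n/2}e^{Cn}
 \qquad\text{for all }N\geq4^n.
\]
We also show that monotonicity fails for log-concave measures, already in
the plane.
\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be a convex body, let $X_1,X_2,\ldots$ be independent
uniform points in $K$, and put
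\[
 P_N=\conv\{X_1,\ldots,X_N\}.
\]
The number of $k$-dimensional faces of $P_N$ is denoted by $f_k(P_N)$. A new
point adds at most one vertex, but it may swallow many old ones. A basic
question, put forward by Vu \cite{Vu}, is whether the expected number of
vertices, and more generally of $k$-faces, nevertheless increases with $N$.

Devillers, Glisse, Goaoc, Moroz and Reitzner \cite{DGGMR} proved this in the
plane. In higher dimensions they showed that the expected number of facets
is eventually increasing when $K$ is smooth. For the Euclidean ball,
Beermann and Reitzner \cite{BeermannReitzner} settled the case of facets, and
Kabluchko, Th\"ale and Zaporozhets \cite{KTZ} that of all faces. Other
rotationally invariant models are treated in
\cite{BGTTTW,KabluchkoThale}. The three-dimensional case is the subject of a
recent preprint of Aiger \cite{Aiger}. We know of no earlier result that
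covers all convex bodies in some dimension $n\geq4$.

One reason for the difficulty is that the rate of growth depends on the
body. In fixed dimension, as $N\to\infty$,
\[
 \E f_k(P_N)\asymp N^{\frac{n-1}{n+1}}
 \qquad\text{or}\qquad
 \E f_k(P_N)\asymp(\log N)^{n-1},
\]
according as $K$ is smooth with positive curvature or is a polytope; see
\cite{BaranyLarman,Barany1989,Reitzner}. In high dimension, Brazitikos and
Pafis \cite{BP} recently found a regime in which the underlying measure plays
almost no role. They proved that for every full-dimensional log-concave
measure there is a sample size $N=e^{\Theta(n)}$ with
\[
 \E f_{n-1}(P_N)=n^{n/2}e^{O(n)}.
\]

In this paper we look for laws that hold for all convex bodies and are not
confined to a window of sample sizes. Our main result,
Theorem~\ref{thm:vertices}, answers Vu's question for vertices. For every
$n\geq2$, every convex body $K\subset\R^n$ and every $N\geq1$,
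\[
 0<\E f_0(P_{N+2})-\E f_0(P_{N+1})\leq\E f_0(P_{N+1})-\E f_0(P_N).
\]
More precisely, we exhibit a strictly positive probability density
$\varrho_K$ on $(0,1)$ such that
\begin{equation}\label{eq:intro-mixture}
 \E f_0(P_{N+1})-\E f_0(P_N)
 =\int_0^1\Prob(S_{N,s}\leq n)\,\varrho_K(s)\,ds,
\end{equation}
where $S_{N,s}$ is binomial with parameters $N$ and $s$.

It matters here that the measure is uniform. In
Proposition~\ref{prop:example} we give even log-concave measures in the plane
for which a larger sample has fewer expected vertices, by an arbitrarily
large factor.

Our second result, Theorem~\ref{thm:facets}, is about facets. For every
convex body and all $M\geq N\geq n+1$,
\[
 \E f_{n-1}(P_M)\geq e^{-Cn}\,\E f_{n-1}(P_N),
\]
and for every $N\geq4^n$,
\[
 \E f_{n-1}(P_N)=n^{n/2}e^{O(n)}\,\E f_0(P_N).
\]
When $N$ is exponential in $n$, the factor $\E f_0(P_N)$ is absorbed by
$e^{O(n)}$ and we recover the estimate of \cite{BP} for convex bodies. For
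larger $N$ the scale $n^{n/2}$ survives as the number of facets per vertex.
Estimates for the face numbers with constants depending on the dimension go
back to B\'ar\'any \cite{Barany1989}; see \cite{Pafis} for log-concave
measures. We do not prove exact monotonicity of $\E f_k(P_N)$ when $k\geq1$
and $n\geq4$.

Let us outline the argument. Suppose that $K$ has volume one. The
barycenters of the caps of volume $w$ form the boundary of a convex body
$M_w$. It is known as the Ulam floating body of $K$ \cite{HSW}, and in
statistics as a zonoid trimmed region \cite{KoshevoyMosler}. Put
$V(w)=\vol_n(M_w)$. As in \cite{BP}, we use the Blaschke--Petkantschin formula
and the second moment of the volume of a random simplex. Here they give an
identity: $\E\vol_n(P_N)$ is the average of $V$ against a beta distribution.
For $n=3$, a passage from the expected volume to sets of this kind appears in
\cite{Aiger}. Together with Efron's identity \cite{Efron}, this leads to
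\eqref{eq:intro-mixture} with $\varrho_K(s)=sV''(s)$.

The heart of the proof is therefore the convexity of $V$. We show that
\[
 V\,V''\geq\frac{(n-1)^2}{n(n+1)}\,(V')^2 .
\]
The second variation of volume contains a Dirichlet energy with a negative
sign. Brunn--Minkowski theory bounds this energy from below, whereas we need
to bound it from above. Its density at a given hyperplane measures the
distance between two points: the barycenter of the section, and the point at
which the hyperplane meets the segment joining the barycenters of the two
pieces of $K$. We control this distance by a sharp weighted isoperimetric
inequality, obtained from Pr\'ekopa's theorem. The estimates for facets then
follow from the convexity of $V$, the random simplex lemma of \cite{BP}, and
the slicing theorem \cite{KlartagLehec}.

The letters $c,C$ denote positive absolute constants whose values may change.
We write $y_+=\max\{y,0\}$ for real $y$, and $du$ for the unnormalized surface
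measure on $S^{n-1}$.

\section{Uniform measures on convex bodies}\label{sec:bodies}

In this section $n\geq2$ and $K\subset\R^n$ is a convex body. Face numbers
are affine invariants, so we assume that $K$ has volume one and barycenter at
the origin. No smoothness is assumed.

For $u\in S^{n-1}$ and $0<w<1$, let $r=r(u,w)$ be the number for which
\[
 K^+=\{x\in K:\ip xu\geq r\},\qquad K^-=\{x\in K:\ip xu\leq r\}
\]
have volumes $w$ and $1-w$. Put
\[
 t(x)=\ip xu-r,\qquad H=\{t=0\},\qquad B=K\cap H,\qquad p=\cH^{n-1}(B).
\]
Let $b_+,b_-,b$ be the barycenters of $K^+,K^-,B$. Let $\Sigma$ be the
covariance of the uniform measure on $B$, a positive definite operator on
$u^\perp$. The distances of $b_+$ and $b_-$ from $H$ are
\[
 g_+=t(b_+),\qquad g_-=-t(b_-).
\]
Since $wb_++(1-w)b_-=0$, we have
\begin{equation}\label{eq:h}
 h:=\ip{b_+}{u}=r+g_+=(1-w)(g_++g_-)>0.
\end{equation}
The segment $[b_-,b_+]$ contains the origin and meets $H$ at the point
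$z=(r/h)b_+$. We set
\[
 D=\ip{\Sigma^{-1}(z-b)}{z-b}.
\]
All these quantities are functions of $(u,w)$.

\subsection{Estimates for one hyperplane}

Fix $u$ and $w$. We use Pr\'ekopa's theorem \cite{Prekopa}, which says that
marginals of log-concave functions are log-concave. Differentiating this
theorem twice is a well-known source of Poincar\'e-type inequalities; see
\cite{BobkovLedoux}. We apply it to a concave function with a single crease
along $H$.

\begin{lemma}\label{lem:crease}
Let $\ell_1,\ell_2$ be affine functions on $\R^n$ with $\ell_2-\ell_1=\beta t$
for some $\beta>0$. Suppose that
\[
 m_1=\int_{K^+}(\ell_1)_+\,dx>0,\qquad m_2=\int_{K^-}(\ell_2)_+\,dx>0.
\]
Then
\[
 \int_B(\ell_1)_+^2\,d\cH^{n-1}\geq2\beta\,\frac{m_1m_2}{m_1+m_2}.
\]
\end{lemma}

\begin{proof}
Choose $\alpha_1>0>\alpha_2$ such that
\begin{equation}\label{eq:balance}
 \alpha_1\int_{K^+}(\ell_1)_+^2\,dx+\alpha_2\int_{K^-}(\ell_2)_+^2\,dx=0,
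\end{equation}
and define
\[
 F(s)=\int_K\bigl(\min\{\ell_1(x)+\alpha_1s,\ \ell_2(x)+\alpha_2s\}\bigr)_+^3\,dx.
\]
The minimum is concave in $(x,s)$, so the integrand is log-concave on
$K\times\R$. Hence $F$ is log-concave. Also $F(0)>0$.

Put $\tau=(\alpha_1-\alpha_2)/\beta$. The first term in the minimum is the
smaller one exactly when $t(x)>\tau s$. By dominated convergence,
\[
 F'(s)=3\alpha_1\int_{K\cap\{t>\tau s\}}(\ell_1+\alpha_1s)_+^2\,dx
      +3\alpha_2\int_{K\cap\{t<\tau s\}}(\ell_2+\alpha_2s)_+^2\,dx.
\]
Thus $F'(0)=0$ by \eqref{eq:balance}, and $F$ attains its maximum at $0$.
Since $H$ meets the interior of $K$, integrals over nearby parallel sections
vary continuously, and we may differentiate once more. As $\ell_1=\ell_2$ on
$H$,
\[
 0\geq F''(0)=6\alpha_1^2m_1+6\alpha_2^2m_2
 -\frac{3(\alpha_1-\alpha_2)^2}{\beta}\int_B(\ell_1)_+^2\,d\cH^{n-1}.
\]
It remains to use the Cauchy--Schwarz inequality in the form
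\[
 (\alpha_1-\alpha_2)^2\leq(\alpha_1^2m_1+\alpha_2^2m_2)
 \left(\frac1{m_1}+\frac1{m_2}\right).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:section}
For every $u\in S^{n-1}$ and $0<w<1$,
\begin{equation}\label{eq:section}
 \frac wp\,(1+D)\leq\frac{2g_+g_-}{h}.
\end{equation}
\end{proposition}

\begin{proof}
For $x\in H$ let
\[
 \ell(x)=\frac{1+\ip{\Sigma^{-1}(z-b)}{x-b}}{1+D}.
\]
Then
\[
 \ell(z)=1,\qquad \int_B\ell^2\,d\cH^{n-1}=\frac p{1+D}.
\]
The line through $b_-$, $z$ and $b_+$ is transversal to $H$. Extend $\ell$ to
the affine function on $\R^n$ that is constant on this line, so that
$\ell(b_+)=\ell(b_-)=1$. Apply Lemma~\ref{lem:crease} with
\[
 \ell_1=\ell-\frac t{2g_+},\qquad
 \ell_2=\ell+\frac t{2g_-},\qquad
 \beta=\frac{g_++g_-}{2g_+g_-}.
\]
We have $\ell_1(b_+)=\ell_2(b_-)=1/2$, and hence $m_1\geq w/2$ and
$m_2\geq(1-w)/2$. The expression $m_1m_2/(m_1+m_2)$ increases in both
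variables. Therefore, by \eqref{eq:h},
\[
 \frac p{1+D}\geq\beta\,w(1-w)=\frac{wh}{2g_+g_-}.\qedhere
\]
\end{proof}

Equality holds in \eqref{eq:section} when a triangle is cut by a line through
one of its vertices. We shall need the exact constant $2$.

\begin{lemma}\label{lem:one-dimensional}
For every $u\in S^{n-1}$ and $0<w<1$,
\begin{equation}\label{eq:cone}
 pg_+\leq\frac n{n+1}\,w,\qquad pg_-\leq\frac n{n+1}\,(1-w),
\end{equation}
and
\begin{equation}\label{eq:h-minus-g}
 h-g_-\geq-\frac{n-1}{n+1}\,g_+.
\end{equation}
\end{lemma}

\begin{proof}
Let $v(s)=\vol_n(K\cap\{t\geq s\})$, so that $v(0)=w$ and $v'(0)=-p$. By the
Brunn--Minkowski inequality, $v^{1/n}$ is concave where it is positive. Hence
\[
 wg_+=\int_0^\infty v(s)\,ds
 \leq w\int_0^\infty\left(1-\frac{ps}{nw}\right)_+^n ds
 =\frac n{n+1}\,\frac{w^2}p.
\]
This is the first part of \eqref{eq:cone}. The second is the same statement
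for $K^-$.

Since $D\geq0$, Proposition~\ref{prop:section} and \eqref{eq:cone} give
\[
 wh\leq2g_+\,pg_-\leq\frac{2n}{n+1}(1-w)g_+.
\]
By \eqref{eq:h}, this says that $w(g_++g_-)\leq\frac{2n}{n+1}g_+$. Now
\eqref{eq:h-minus-g} follows from $h-g_-=g_+-w(g_++g_-)$.
\end{proof}

\subsection{The volume of the Ulam floating bodies}

For $0<w<1$ define
\[
 M_w=\left\{\frac1w\int_Kx\,\varphi(x)\,dx:\ 0\leq\varphi\leq1,\
 \int_K\varphi\,dx=w\right\},
 \qquad V(w)=\vol_n(M_w).
\]
This is a compact convex set. The scalar product with $u$ is largest for
$\varphi=\1_{K^+}$, so the support function of $M_w$ is the function
$h(\cdot,w)$ of \eqref{eq:h}. Taking for $\varphi$ the indicator of
$(1-w^{1/n})y+w^{1/n}K$, with $y\in K$, we see that
\begin{equation}\label{eq:inclusions}
 (1-w^{1/n})K\subset M_w\subset K.
\end{equation}
Replacing $\varphi$ by $1-\varphi$ gives $wM_w=-(1-w)M_{1-w}$, and hence
\begin{equation}\label{eq:near-one}
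 V(w)\leq\left(\frac{1-w}w\right)^n.
\end{equation}

We write $\nabla$ and $\nabla^2$ for the gradient and Hessian on the sphere,
and a subscript $w$ for differentiation in $w$. The next lemma contains
Dupin's classical theorems on floating bodies. We include the proof because
$K$ need not be smooth.

\begin{lemma}\label{lem:dupin}
On $S^{n-1}\times(0,1)$ the function $r$ is of class $C^1$ and $h$ is of class
$C^2$. Moreover,
\begin{equation}\label{eq:dupin-u}
 \nabla r+ru=b,\qquad \nabla h+hu=b_+,\qquad
 A:=\nabla^2h+hI=\frac pw\,\Sigma,
\end{equation}
and
\begin{equation}\label{eq:dupin-w}
 r_w=-\frac1p,\qquad h_w=-\frac{g_+}w,\qquad
 h_{ww}=\frac1{w^2}\left(2g_+-\frac wp\right).
\end{equation}
\end{lemma}

\begin{proof}
Consider the open set of pairs $(\xi,s)\in(\R^n\setminus\{0\})\times\R$ for
which the hyperplane $H_{\xi,s}=\{x:\ip x\xi=s\}$ meets the interior of $K$,
and let
\[
 \Phi(\xi,s)=\int_K(\ip x\xi-s)_+\,dx.
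\]
With $\bar x=(x,-1)$, the gradient and the Hessian of $\Phi$ are
\[
 \int_{K\cap\{\ip x\xi\geq s\}}\bar x\,dx
 \qquad\text{and}\qquad
 \frac1{\norm\xi_2}\int_{K\cap H_{\xi,s}}\bar x\otimes\bar x\,d\cH^{n-1}(x).
\]
To obtain the second formula, write nearby hyperplanes as graphs over a fixed
one. Since $\cH^{n-1}(H_{\xi,s}\cap\partial K)=0$, dominated convergence
justifies the differentiation and shows that the result is continuous. Thus
$\Phi$ is of class $C^2$.

Extend $r$ and $h$ to $1$-homogeneous functions of $\xi$. Then $r$ is
determined by $-\Phi_s(\xi,r)=w$, and $\Phi_{ss}>0$. By the implicit function
theorem $r$ is of class $C^1$, and at $\xi=u$ we have $\partial_\xi r=b$ and
$r_w=-1/p$. Next, $wh=\Phi(\xi,r)+wr$, so
\[
 \partial_\xi(wh)=\Phi_\xi(\xi,r)=wb_+,\qquad (wh)_w=r.
\]
Both right-hand sides are of class $C^1$, so $h$ is of class $C^2$. At
$\xi=u$,
\[
 \partial_\xi^2(wh)=\int_Bx\otimes x\,d\cH^{n-1}(x)-p\,b\otimes b=p\,\Sigma.
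\]
For a $1$-homogeneous function $h$, the Euclidean gradient at $u$ is
$\nabla h+hu$, and the Euclidean Hessian restricted to $u^\perp$ is
$\nabla^2h+hI$. This proves \eqref{eq:dupin-u}. Finally,
\eqref{eq:dupin-w} follows from $wh_w+h=r$ and $wh_{ww}+2h_w=-1/p$.
\end{proof}

We now compute the first two variations of the volume. The operator that
appears is the one in Hilbert's proof of the Brunn--Minkowski inequality; see
\cite{Colesanti} for a modern account.

\begin{lemma}\label{lem:variation}
The function $V$ is of class $C^2$ on $(0,1)$, and
\begin{align}
 nV&=\int_{S^{n-1}}h\det A\,du,\qquad
 -wV'=\int_{S^{n-1}}g_+\det A\,du,\label{eq:first-variation}\\
 w^2V''&=\int_{S^{n-1}}
 \left(2g_++(n-1)\frac{g_+^2}h-\frac wp\,(1+D)\right)\det A\,du.
 \label{eq:second-variation}
\end{align}
\end{lemma}

\begin{proof}
The surface area measure of $M_w$ is $\det A\,du$, which gives the formula for
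$nV$; see \cite{Schneider}. We claim that
\begin{align}
 V'&=\int h_w\det A\,du,\label{eq:general-first}\\
 V''&=\int\left(h_{ww}+(n-1)\frac{h_w^2}h-\ip{A^{-1}\eta}{\eta}\right)\det A\,du,
 \qquad \eta=h\,\nabla\!\left(\frac{h_w}h\right).\label{eq:general-second}
\end{align}

First let $h$ be any smooth positive function of $(u,w)$ for which
$A=\nabla^2h+hI$ is positive definite, and let $V=\frac1n\int h\det A\,du$. The
cofactor tensor $U=(\det A)A^{-1}$ is divergence-free \cite{ChengYau}. Hence
the operator
\[
 \cL\psi=\tr\bigl(U(\nabla^2\psi+\psi I)\bigr)
 =\operatorname{div}(U\nabla\psi)+\psi\tr U
\]
is symmetric with respect to $du$. We have $\cL h=(n-1)\det A$ and
$(\det A)_w=\cL h_w$. Therefore
\[
 nV'=\int(h_w\det A+h\,\cL h_w)\,du=n\int h_w\det A\,du,
\]
and then
\[
 V''=\int(h_{ww}\det A+h_w\,\cL h_w)\,du.
\]
With $\psi=h_w/h$, integration by parts gives
\[
 \int h\psi\,\cL(h\psi)\,du
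 =\int h\psi^2\,\cL h\,du-\int h^2\ip{U\nabla\psi}{\nabla\psi}\,du.
\]
This proves the claim for smooth $h$.

The three integrals expressing $V$, $V'$ and $V''$ involve derivatives of $h$
of order at most two. Let $J\subset(0,1)$ be a compact interval, and
approximate our function $h$ by smooth functions in $C^2(S^{n-1}\times J)$.
Positivity of $h$ and $A$ is eventually preserved, and the three integrals
converge uniformly on $J$. So $V$ is of class $C^2$ and the claim holds in
general.

By Lemma~\ref{lem:dupin}, $h_w/h=(r/h-1)/w$. Consequently,
\[
 \eta=\frac1w\left(\nabla r-\frac rh\nabla h\right)=\frac{b-z}w,
 \qquad
 \ip{A^{-1}\eta}{\eta}=\frac D{wp}.
\]
Substituting this and \eqref{eq:dupin-w} into \eqref{eq:general-first} and
\eqref{eq:general-second} completes the proof.
\end{proof}

\begin{theorem}\label{thm:convexity}
On $(0,1)$ we have $V>0$, $V'<0$ and
\[
 V\,V''\geq\frac{(n-1)^2}{n(n+1)}\,(V')^2.
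\]
In particular, $V''>0$.
\end{theorem}

\begin{proof}
The signs of $V$ and $V'$ are given by \eqref{eq:first-variation}. By
Proposition~\ref{prop:section} and then \eqref{eq:h-minus-g},
\[
 2g_++(n-1)\frac{g_+^2}h-\frac wp\,(1+D)
 \geq\frac{g_+}h\bigl(2(h-g_-)+(n-1)g_+\bigr)
 \geq\frac{(n-1)^2}{n+1}\,\frac{g_+^2}h.
\]
Hence \eqref{eq:second-variation}, the Cauchy--Schwarz inequality and
\eqref{eq:first-variation} give
\[
 w^2V''\geq\frac{(n-1)^2}{n+1}\int_{S^{n-1}}\frac{g_+^2}h\det A\,du
 \geq\frac{(n-1)^2}{n+1}\,\frac{(wV')^2}{nV}.\qedhere
\]
\end{proof}

In the rest of the paper we write
\[
 a(w)=-V'(w).
\]
This function is positive and decreasing. By \eqref{eq:inclusions} and
\eqref{eq:near-one}, $V(0+)=1$ and $V(1-)=0$. Also
$a(1-)\leq V(w)/(1-w)$ for every $w$, and so $a(1-)=0$ by
\eqref{eq:near-one}, since $n\geq2$. Thus
\begin{equation}\label{eq:a}
 1-V(w)=\int_0^wa(s)\,ds,\qquad
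 a(w)=\int_w^1V''(s)\,ds,\qquad
 \int_0^1sV''(s)\,ds=\int_0^1a(w)\,dw=1.
\end{equation}

\subsection{A formula for the expected volume}

Let $\Delta=\Delta(u,w)$ be the $(n-1)$-dimensional volume of the simplex
spanned by $n$ independent uniform points in $B$. The affine
Blaschke--Petkantschin formula \cite[Theorem~7.2.7]{SchneiderWeil} states
that, for measurable $G\geq0$ on $(\R^n)^n$,
\[
 \int G=\frac{(n-1)!}2\int_{S^{n-1}}\int_\R\int_{(H_{u,r})^n}
 G\cdot\cH^{n-1}(\conv\{x_1,\ldots,x_n\})
 \prod_{i=1}^nd\cH^{n-1}(x_i)\,dr\,du.
\]
Let $N\geq n+1$. Then $P_N$ is almost surely full-dimensional and simplicial.
Given that $n$ of the sample points span $H$, they form a facet with outer
normal $u$ with probability $(1-w)^{N-n}$. Adding the contributions of the two
orientations cancels the factor $1/2$, and $|dr|=dw/p$. Hence, if $r_F$ is
the signed distance from the origin to the hyperplane of a facet $F$, then for
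$j\in\{0,1\}$ and continuous $\phi$,
\begin{multline}\label{eq:facet-sum}
 \E\sum_F\phi(r_F)\,\cH^{n-1}(F)^j\\
 =\binom Nn(n-1)!\int_0^1(1-w)^{N-n}
 \int_{S^{n-1}}\phi(r)\,p^{n-1}\,\E\Delta^{j+1}\,du\,dw.
\end{multline}
The integral converges absolutely, because the sum on the left is bounded
when $\phi$ is replaced by $|\phi|$.

Let $W_{k,N}$ denote the $k$-th smallest of $N$ independent uniform points in
$(0,1)$. Its density is
\begin{equation}\label{eq:order-density}
 k\binom Nk w^{k-1}(1-w)^{N-k}=N\,\Prob(S_{N-1,w}=k-1).
\end{equation}

\begin{proposition}\label{prop:volume}
For every $N\geq n+1$,
\[
 \E\vol_n(P_N)=\E\,V(W_{n+1,N}).
\]
\end{proposition}

\begin{proof}
We have $\vol_n(P_N)=\frac1n\sum_Fr_F\,\cH^{n-1}(F)$, whether or not $P_N$
contains the origin. Expanding the square of a determinant, as in the proof of
\cite[Lemma~4.1]{BP}, gives the classical identity
\[
 \E\Delta^2=\frac{n!}{((n-1)!)^2}\det\Sigma.
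\]
Also $p^{n-1}\det\Sigma=w^{n-1}\det A$ by \eqref{eq:dupin-u}. Thus
\eqref{eq:facet-sum} yields
\[
 \E\vol_n(P_N)=\binom Nn\int_0^1(1-w)^{N-n}w^{n-1}
 \int_{S^{n-1}}r\det A\,du\,dw.
\]
Since $r=h-g_+$, the inner integral equals $nV+wV'$ by
\eqref{eq:first-variation}. Therefore
\begin{align*}
 \E\vol_n(P_N)&=\binom Nn\int_0^1(1-w)^{N-n}\bigl(w^nV(w)\bigr)'\,dw\\
 &=\binom Nn(N-n)\int_0^1w^n(1-w)^{N-n-1}V(w)\,dw.
\end{align*}
The boundary terms vanish because $V$ is bounded and $N>n$. By
\eqref{eq:order-density}, the last expression is $\E\,V(W_{n+1,N})$.
\end{proof}

\subsection{The theorem for vertices}

\begin{theorem}\label{thm:vertices}
Let $n\geq2$, and let $P_N$ be the convex hull of $N$ independent uniform
points in a convex body $K\subset\R^n$. Then $N\mapsto\E f_0(P_N)$ is strictly
increasing and concave on the positive integers. More precisely, with $K$
normalized as above, $\varrho_K(s)=sV''(s)$ is a strictly positive probability
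density on $(0,1)$, and for every $N\geq1$,
\begin{equation}\label{eq:increment}
 \E f_0(P_{N+1})-\E f_0(P_N)=\int_0^1\Prob(S_{N,s}\leq n)\,\varrho_K(s)\,ds.
\end{equation}
\end{theorem}

\begin{proof}
The assertion about $\varrho_K$ follows from Theorem~\ref{thm:convexity} and
\eqref{eq:a}. For $N\geq n+1$, Proposition~\ref{prop:volume} and \eqref{eq:a}
give
\[
 1-\E\vol_n(P_N)=\int_0^1a(w)\,\Prob(W_{n+1,N}>w)\,dw
 =\int_0^1a(w)\,\Prob(S_{N,w}\leq n)\,dw.
\]
The first and last expressions also agree for $0\leq N\leq n$, when both are
equal to $1$; here $P_0=\varnothing$.

Almost surely, $X_N$ is a vertex of $P_N$ exactly when it lies outside
$P_{N-1}$. Since $P_{N-1}\subset K$, this gives Efron's identity
$\E f_0(P_N)=N(1-\E\vol_n(P_{N-1}))$. Hence, for every $N\geq1$,
\begin{equation}\label{eq:vertices-a}
 \E f_0(P_N)=\int_0^1a(w)\,N\,\Prob(S_{N-1,w}\leq n)\,dw.
\end{equation}
Put $\Psi_N(s)=\E\min\{S_{N,s},n+1\}$. Then $\Psi_N(0)=0$ and
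$\Psi_N'(w)=N\,\Prob(S_{N-1,w}\leq n)$. By \eqref{eq:a} and Tonelli's theorem,
\[
 \E f_0(P_N)=\int_0^1\Psi_N(s)\,V''(s)\,ds.
\]
An additional trial raises $\min\{S_{N,s},n+1\}$ by one if it is a success and
$S_{N,s}\leq n$, and otherwise leaves it unchanged. Therefore
\[
 \Psi_{N+1}(s)-\Psi_N(s)=s\,\Prob(S_{N,s}\leq n),
\]
which proves \eqref{eq:increment}. For $0<s<1$, the probability
$\Prob(S_{N,s}\leq n)$ is positive and non-increasing in $N$. The same is
then true of the right-hand side of \eqref{eq:increment}.
\end{proof}

\begin{corollary}[Missing volume]\label{cor:missing}
For every convex body $K\subset\R^n$, $n\geq2$, and all $M>N\geq1$,
\[
 \E\vol_n(K\setminus P_M)>\frac{N+1}{M+1}\,\E\vol_n(K\setminus P_N).
\]
\end{corollary}

\begin{proof}
By Efron's identity this is the inequality $\E f_0(P_{M+1})>\E f_0(P_{N+1})$.
\end{proof}

\begin{corollary}[Dimensions two and three]\label{cor:low}
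If $n\in\{2,3\}$ and $0\leq k\leq n-1$, then $\E f_k(P_N)$ is strictly
increasing and strictly concave for $N\geq n+1$.
\end{corollary}

\begin{proof}
For $N\geq n$ the probability in \eqref{eq:increment} is strictly decreasing
in $N$. A polygon has $f_1=f_0$, and a simplicial $3$-polytope has
$f_1=3f_0-6$ and $f_2=2f_0-4$.
\end{proof}

\section{Why log-concavity is not enough}

Many results on random polytopes in convex bodies extend to log-concave
measures, but Theorem~\ref{thm:vertices} does not. The reason is that the
level sets of a log-concave density can be round at one level and polygonal at
a much lower one.

\begin{proposition}\label{prop:example}
For every $L>1$ there are an even log-concave probability measure $\mu$ on
$\R^2$ and integers $M>N$ such that the convex hulls of independent points
with law $\mu$ satisfy
\[
 \E f_0(P_N)>L\,\E f_0(P_M).
\]
\end{proposition}

\begin{proof}
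Let $R$ be large, and let $\mu$ have density
\[
 f(x)=Z^{-1}\exp\bigl(-\max\{\norm x_2/2,\ \norm x_1-R\}\bigr).
\]
The maximum equals $\norm x_2/2$ when $\norm x_2\leq R$, and it equals
$\norm x_1-R$ when $\norm x_1\geq2R$. In particular $c\leq Z\leq C$. For
every $m\geq1$,
\begin{equation}\label{eq:efron-mu}
 \E f_0(P_{m+1})=(m+1)\int_{\R^2}\Prob(x\notin P_m)f(x)\,dx.
\end{equation}

First take $m=\lceil e^{R/2}/\sqrt R\rceil$. If $\rho=\norm x_2\in[R-1,R]$,
the half-plane $\{y:\ip yx\geq\rho^2\}$ has measure at most
\[
 C\int_\rho^\infty s\arccos(\rho/s)\,e^{-s/2}\,ds
 \leq C\int_\rho^\infty\sqrt{s^2-\rho^2}\,e^{-s/2}\,ds
 \leq C\sqrt R\,e^{-R/2}.
\]
With probability at least $c$ it contains no sample point, and then
$x\notin P_m$. The annulus of such points $x$ has measure at least
$cRe^{-R/2}$. Thus, for $N=m+1$,
\begin{equation}\label{eq:example-lower}
 \E f_0(P_N)\geq c\sqrt R.
\end{equation}

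Now take $m=\lceil e^{4R}\rceil$. Two distinct lines through $x$ determine
four closed sectors, and $x\in P_m$ if each sector contains a sample point.
If all four have measure at least $q$, it follows that
\begin{equation}\label{eq:sectors}
 \Prob(x\notin P_m)\leq4e^{-mq}.
\end{equation}
By symmetry it suffices to consider $x_1\geq x_2\geq0$. Write $s=x_1+x_2$.

If $s\leq2R$, use the lines parallel to the axes. Each sector contains one of
the sets $\{\pm y_1\geq2R,\ \pm y_2\geq2R\}$, so we may take $q=ce^{-3R}$.
Such points contribute at most $4(m+1)\exp(-ce^R)\leq1$ to
\eqref{eq:efron-mu}.

If $s>2R$, we claim that we may take $q=c(1+x_2)e^{R-s}$. For $x_2\leq1$ use
the same lines. Each sector contains one of the sets
$\{\pm y_1\geq x_1,\ \pm y_2\geq x_2\}$, of measure $Z^{-1}e^{R-s}$. For
$x_2>1$ use the lines $y_2=x_2$ and $y_1+y_2=s$. Two of the sectors contain,
respectively, the sets
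\[
 \{0\leq y_2\leq x_2,\ y_1\geq s-y_2\},\qquad
 \{x_2\leq y_2\leq s,\ y_1\geq s-y_2\},
\]
of measures $Z^{-1}x_2e^{R-s}$ and $Z^{-1}x_1e^{R-s}$. The other two contain
the images of these sets under $y_1\mapsto-y_1$. This proves the claim.

For $M=m+1$, we deduce from \eqref{eq:efron-mu} and \eqref{eq:sectors} that
\begin{align*}
 \E f_0(P_M)
 &\leq1+C\int_0^\infty\!\int_{2x_2}^\infty me^{R-s}
 \exp\bigl(-c(1+x_2)me^{R-s}\bigr)\,ds\,dx_2\\
 &\leq1+C\int_0^\infty\min\left\{\frac1{1+x_2},\ me^{R-2x_2}\right\}dx_2
 \leq C\log R,
\end{align*}
where the last integral is split at $x_2=3R$. Comparing with
\eqref{eq:example-lower} and taking $R$ large finishes the proof.
\end{proof}

\section{The expected number of facets}

We return to the uniform measure on a convex body, and to the notation of
Section~\ref{sec:bodies}.

\subsection{Facets and the derivative of the volume}

We need two facts about the $(n-1)$-dimensional convex body $B$:
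\begin{equation}\label{eq:slicing}
 e^{-Cn}p^2\leq\det\Sigma\leq e^{Cn}p^2,
 \qquad
 e^{-Cn}\frac p{\sqrt{n!}}\leq\E\Delta\leq e^{Cn}\frac p{\sqrt{n!}}.
\end{equation}
The first says that the isotropic constant of $B$ lies between two absolute
constants. Its lower bound is classical, and its upper bound is the slicing
theorem of Klartag and Lehec \cite{KlartagLehec}. The second is
\cite[Lemma~4.1]{BP}, applied to the uniform density on $B$.

\begin{proposition}\label{prop:facets}
For every $N\geq n+1$,
\[
 n^{n/2}e^{-Cn}\,\E\,a(W_{n,N})
 \leq\E f_{n-1}(P_N)
 \leq n^{n/2}e^{Cn}\,\E\,a(W_{n,N}).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:facet-sum},
\begin{equation}\label{eq:facet-count}
 \E f_{n-1}(P_N)=\binom Nn(n-1)!\int_0^1(1-w)^{N-n}
 \int_{S^{n-1}}p^{n-1}\,\E\Delta\,du\,dw.
\end{equation}
By \eqref{eq:slicing} and \eqref{eq:dupin-u}, the quantity $p^{n-1}\E\Delta$
is within a factor $e^{Cn}$ of
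\[
 \frac{p^{n-1}\det\Sigma}{p\sqrt{n!}}=\frac{w^{n-1}\det A}{p\sqrt{n!}}.
\]
Since $h\geq(1-w)g_-$, the estimates \eqref{eq:cone} and \eqref{eq:section}
give
\[
 \frac{g_+}w\leq\frac1p\leq\frac{2g_+}{w(1-w)}.
\]
In view of \eqref{eq:first-variation},
\[
 a(w)\leq\int_{S^{n-1}}\frac{\det A}p\,du\leq\frac{2a(w)}{1-w}.
\]
Insert these bounds in \eqref{eq:facet-count} and write $W=W_{n,N}$. By
\eqref{eq:order-density} and Stirling's formula,
\[
 n^{n/2}e^{-Cn}\,\E\,a(W)\leq\E f_{n-1}(P_N)
 \leq n^{n/2}e^{Cn}\,\E\frac{a(W)}{1-W}.
\]
The function $a$ decreases and $1/(1-w)$ increases. Chebyshev's association
inequality therefore gives
\[
 \E\frac{a(W)}{1-W}\leq\E\,a(W)\cdot\E\frac1{1-W}
 =\frac N{N-n}\,\E\,a(W)\leq(n+1)\,\E\,a(W).\qedhere
\]
\end{proof}

Let
\[
 \bar a(w)=\frac{1-V(w)}w=\frac1w\int_0^wa(s)\,ds.
\]
Like $a$, this function is decreasing.

\begin{lemma}\label{lem:average}
If $0<w\leq2^{-n}$, then $\bar a(w)\leq n2^na(w)$.
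\end{lemma}

\begin{proof}
Let $h_K$ be the support function of $K$. The distance from the barycenter of
a convex body to a supporting hyperplane is at least $1/(n+1)$ of the
corresponding width. For $K^+$ this gives $h_K-r\leq(n+1)g_+$, that is,
$h_K-h\leq ng_+$. Minkowski's first inequality \cite{Schneider} for $M_w$ and
$K$ reads
\[
 \frac1n\int_{S^{n-1}}h_K\det A\,du\geq V^{(n-1)/n}.
\]
Hence, by \eqref{eq:first-variation},
\[
 wa(w)\geq\frac1n\int_{S^{n-1}}(h_K-h)\det A\,du
 \geq V^{(n-1)/n}\bigl(1-V^{1/n}\bigr)\geq\frac{V(1-V)}n.
\]
For $w\leq2^{-n}$ we have $V(w)\geq2^{-n}$ by \eqref{eq:inclusions}.
\end{proof}

\subsection{The theorem for facets}

\begin{theorem}\label{thm:facets}
There is an absolute constant $C>0$ for which the following holds. Let
$n\geq2$, and let $P_N$ be the convex hull of $N$ independent uniform points
in a convex body $K\subset\R^n$. For all $M\geq N\geq n+1$,
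\begin{equation}\label{eq:almost-monotone}
 \E f_{n-1}(P_M)\geq e^{-Cn}\,\E f_{n-1}(P_N).
\end{equation}
For all $N\geq4^n$,
\begin{equation}\label{eq:ratio}
 n^{n/2}e^{-Cn}\,\E f_0(P_N)\leq\E f_{n-1}(P_N)\leq n^{n/2}e^{Cn}\,\E f_0(P_N),
\end{equation}
and the upper bound holds for all $N\geq n+1$.
\end{theorem}

\begin{proof}
If the order statistics are formed from a single sequence, then
$W_{n,M}\leq W_{n,N}$. Since $a$ is decreasing,
\eqref{eq:almost-monotone} follows from Proposition~\ref{prop:facets}.

Write $W=W_{n,N}$. Keeping only the event $S_{N-1,w}=n-1$ in
\eqref{eq:vertices-a}, and using \eqref{eq:order-density}, we get
$\E\,a(W)\leq\E f_0(P_N)$. With Proposition~\ref{prop:facets}, this proves the
upper bound in \eqref{eq:ratio}.

Now let $N\geq4^n$. Efron's identity, Proposition~\ref{prop:volume} and
\eqref{eq:order-density} give
\[
 \E f_0(P_N)=N\,\E\bigl[1-V(W_{n+1,N-1})\bigr]
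 =(n+1)\,\E\,\bar a(W_{n+2,N})\leq(n+1)\,\E\,\bar a(W).
\]
Since $\E W=n/(N+1)$, Markov's inequality shows that
$\Prob(W>2^{-n})\leq n2^{-n}\leq1/2$. As $\bar a$ is decreasing,
Lemma~\ref{lem:average} yields
\[
 \E\,\bar a(W)\leq2\,\E\bigl[\bar a(W)\1_{\{W\leq2^{-n}\}}\bigr]
 \leq n2^{n+1}\,\E\,a(W).
\]
The lower bound in \eqref{eq:ratio} now follows from
Proposition~\ref{prop:facets}.
\end{proof}

\begin{remark}\rm
We do not know whether the factor $e^{-Cn}$ in \eqref{eq:almost-monotone} can
be removed when $n\geq4$. The expected volume involves $\E\Delta^2$, which is
a determinant, and this is what permits the integration by parts in
Lemma~\ref{lem:variation}. The expected number of facets involves $\E\Delta$.
The comparison between the two depends on the affine shape of the section, and
\eqref{eq:slicing} controls it only up to exponential factors.
\end{remark}

\end{document}
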